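\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\del}{\delta}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zmn}{\mathbb{Z}_m^n}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Lp}{\mathcal{L}_p}

\begin{document}
\title{Quasisymmetric rigidity of Banach spaces of large cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Ribe, uniformly homeomorphic Banach spaces have the same finite-dimensional subspaces, up to a bounded distortion. We prove the same for quasisymmetrically equivalent spaces, provided that one of them has finite infimal cotype greater than $2$ and a unit ball that embeds uniformly in Hilbert space. We then show that for $2<p<\infty$, a Banach space that is quasisymmetrically equivalent to $\ell_p$ is linearly isomorphic to $\ell_p$.
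\end{abstract}
\maketitle

\section{Introduction}

A recurring theme in the non-linear geometry of Banach spaces is that maps with only weak metric control still preserve linear structure. Ribe showed that a uniform homeomorphism preserves finite-dimensional subspaces up to a bounded distortion \cite{Ribe}. Johnson, Lindenstrauss and Schechtman showed that $\ell_p$, $1<p<\infty$, is determined up to isomorphism by its uniform structure \cite{JLS}. Much less is known about quasisymmetric maps, which control ratios of distances and may expand one region arbitrarily more than another. Their theory in Banach spaces was developed by V\"ais\"al\"a, who raised the problem of classifying Banach spaces up to such maps \cite[Problems 8.3.1 and 8.3.3]{Vaisala}. In this paper we prove quasisymmetric versions of both theorems for spaces of cotype greater than $2$.

All Banach spaces are real, and $L_p=L_p[0,1]$. Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f\colon X\to Y$ is \emph{$\eta$-quasisymmetric} if
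$$\frac{\|f(x')-f(x)\|}{\|f(x'')-f(x)\|}\leq \eta\left(\frac{\|x'-x\|}{\|x''-x\|}\right)$$
for all distinct $x,x',x''\in X$. If $f$ is also onto, then $X$ and $Y$ are \emph{$\eta$-quasisymmetrically equivalent}. The space $X$ is \emph{$D$-finitely representable} in $Y$ if each finite-dimensional subspace of $X$ embeds linearly in $Y$ with distortion at most $D$. Finally, $X$ has \emph{cotype} $q\in[2,\infty)$ if there is a constant $C$ such that
$$\sum_{i=1}^k\|x_i\|^q\leq C^q\,\E\Big\|\sum_{i=1}^k\pm x_i\Big\|^q$$
for all $x_1,\dots,x_k\in X$, where the signs are independent and uniform. We write $q_X$ for the infimum of such $q$, with $q_X=\infty$ if there is none.

Mendel and Naor gave a metric characterization of cotype \cite{MN}, and Naor deduced from it the following result \cite{Naor}.

\begin{theorem}[Naor]\label{Naor thm} If a Banach space $X$ embeds quasisymmetrically in a Banach space $Y$ of non-trivial type, then $q_X\leq q_Y$.
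\end{theorem}

Veomett and Wildrick studied the invariance of metric cotype under wider classes of maps and spaces, and asked how generally Theorem \ref{Naor thm} holds \cite[Section 5]{VW}. Some hypothesis on $Y$ is needed: Cheng and Liu have embedded a snowflake of $c_0$ isometrically in a space of finite cotype \cite{CL}. We use the following hypothesis.

\begin{definition} The class $\U$ consists of the infinite-dimensional Banach spaces of finite cotype whose unit ball embeds uniformly in a Hilbert space.
\end{definition}

Among infinite-dimensional spaces, $\U$ contains the $L_p$-spaces for $1\leq p<\infty$, all separable Banach lattices of finite cotype \cite{OS}, \cite{Chaatit}, the non-commutative $L_p$-spaces for $1\leq p<\infty$ \cite{Raynaud}, and the subspaces of all of these.

Theorem \ref{Naor thm} preserves a single number. Our main result shows that the entire local structure is preserved.

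\begin{theorem}\label{Ribe thm} Let $Y\in\U$ satisfy $q_Y>2$. If a Banach space $X$ is $\eta$-quasisymmetrically equivalent to $Y$, then each of $X$ and $Y$ is $D$-finitely representable in the other, where $D$ depends only on $\eta$.
\end{theorem}

Thus $X$ and $Y$ have the same Rademacher types and cotypes, and one is superreflexive if and only if the other is. Theorem \ref{Ribe thm} follows from a statement about embeddings, which describes the case of equality in Naor's inequality.

\begin{theorem}\label{embedding thm} Suppose that a Banach space $X$ admits an $\eta$-quasisymmetric embedding in $Y\in\U$. Then $q_X\leq q_Y$. If $q_X=q_Y>2$, then $X$ is $D$-finitely representable in $Y$, where $D$ depends only on $\eta$.
\end{theorem}

The first assertion overlaps with Theorem \ref{Naor thm}. For $L_1$ and the trace class it also follows from Naor's argument and the recent sharp metric cotype inequalities of \cite{CWX} and \cite{JLW}. The second assertion is the main point. It fails if $q_X=q_Y=2$ or if $2<q_X<q_Y$, since $L_p$ embeds quasisymmetrically in $L_q$ whenever $1\leq p<q<\infty$; see \cite{Naor}.

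The main tool is a Fourier estimate on a discrete torus, placed in $\ell_p^n$ as in \cite{Naor}. Turning a proportion $\beta$ of the coordinates by half a revolution is a move of length about $(\beta n)^{1/p}$. On average, a Hilbert-valued function changes no more under this move than when every coordinate is turned by an angle of about $\beta^{1/2}$. For $p>2$ the second move is much shorter than the first. We apply this observation to the \emph{increments} of a quasisymmetric map, and find that they are almost additive. The linear cotype inequality then limits how much the map can stretch small scales in these directions. Quasisymmetry transfers the bound to all other directions.

The second part of the paper sharpens this bound for maps into $L_p$ and uses it to construct linear projections. For $2<p<\infty$, the separable infinite-dimensional \emph{$\Lp$-spaces} are, up to isomorphism, the complemented subspaces of $L_p$ that are not isomorphic to a Hilbert space \cite{LP}, \cite{LR}.

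\begin{theorem}\label{lp thm} Let $2<p<\infty$. A Banach space that is quasisymmetrically equivalent to $\ell_p$ is linearly isomorphic to $\ell_p$. A Banach space that is quasisymmetrically equivalent to a separable infinite-dimensional $\Lp$-space is an $\Lp$-space.
\end{theorem}

\begin{corollary}\label{subspace cor} Let $2<p<\infty$, let $Y$ be $\ell_p$ or $L_p$, and let $X$ be a Banach space with $q_X\geq p$. Then $X$ embeds quasisymmetrically in $Y$ if and only if it is linearly isomorphic to a subspace of $Y$.
\end{corollary}

To our knowledge, no infinite-dimensional Banach space was previously known to be determined by its quasisymmetric structure. Our methods do not decide whether $\ell_p$ is so determined when $1\leq p\leq2$. For $L_p$ they fall short of an isomorphism, which we expect to exist.

\begin{conjecture} For $2<p<\infty$, every Banach space that is quasisymmetrically equivalent to $L_p$ is linearly isomorphic to $L_p$.
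\end{conjecture}

\section{Classes of mappings}

We write $B_X$ for the closed unit ball of $X$. A \emph{uniform embedding} is a uniformly continuous injection whose inverse is uniformly continuous. The inverse of an $\eta$-quasisymmetric homeomorphism is quasisymmetric, with a distortion function depending only on $\eta$.

Let $f\colon X\to Y$ be an $\eta$-quasisymmetric embedding of Banach spaces. As $X$ is connected, by \cite[Theorem 11.3]{Heinonen} we may and do assume that
$$\eta(t)=H\max\{t^\alpha,t^{1/\alpha}\},$$
where $H\geq1$ and $0<\alpha\leq1$ depend only on the original function $\eta$. Unless stated otherwise, the symbols $\lesssim$ and $\asymp$ hide constants that depend only on $\eta$. Define
$$\rho(x,r)=\rho_f(x,r)=\sup\{\|f(x')-f(x)\|:\|x'-x\|\leq r\}.$$
This function is non-decreasing in $r$ and lower semicontinuous in $x$.

\begin{lemma}\label{rho lemma} For distinct $x,x'\in X$ and $r,t>0$,
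\begin{itemize}
\item[(i)] $\|f(x')-f(x)\|\leq\rho(x,\|x'-x\|)\leq H\|f(x')-f(x)\|$,
\item[(ii)] $\rho(x,tr)\leq\eta(t)\rho(x,r)$,
\item[(iii)] $\rho(x',r)\leq2\eta(1+\|x'-x\|/r)\,\rho(x,r)$.
\end{itemize}
The restriction of $f$ to any ball is a uniform embedding with bounded image.
\end{lemma}

\begin{proof} Statement (i) follows from the definition. For (ii), compare a point of $x+trB_X$ with a different point at distance exactly $r$ from $x$. For (iii), note that $\rho(x',r)\leq2\rho(x,r+\|x'-x\|)$ and apply (ii). Finally, (i) and (ii) give
$$\frac{\rho(x,1)}{H\eta(1/\|x'-x\|)}\leq\|f(x')-f(x)\|\leq\eta(\|x'-x\|)\rho(x,1),$$
and by (iii) the function $\rho(\cdot,1)$ is bounded above and away from zero on each ball.
\end{proof}

We will pass from bi-Lipschitz maps to linear maps by means of the following form of Ribe's theorem; see \cite{HM}, \cite{Bourgain} and \cite{GNS}. A \emph{$\del$-net} is a maximal $\del$-separated subset.

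\begin{theorem}[Ribe, Bourgain]\label{discretization} For each finite-dimensional normed space $E$ there is $\del_E>0$ with the following property. If $\del\leq\del_E$ and a $\del$-net of $B_E$ embeds in an infinite-dimensional Banach space $Y$ with bi-Lipschitz distortion $D$, then $E$ embeds linearly in $Y$ with distortion at most $3D$.
\end{theorem}

\section{The discrete torus}\label{torus section}

Let $m\geq4$ be even, and give $\Zmn$ the uniform probability measure. For a vector-valued function $v$ on $\Zmn$ and $a\in\Zmn$, set
$$\tau_av=v(\cdot+a)\quad\text{and}\quad\Delta_av=\tau_av-v.$$
For an integer $1\leq l\leq m/4$, let $P_lv$ be the average of $\tau_\del v$ over $\del\in\{-l,\dots,l\}^n$. The $j$th standard basis vector is $\mathbf{e}_j$. The following lemma is a variant of the Fourier-analytic proof that Hilbert space has metric cotype $2$ \cite[Proposition 3.1]{MN}.

\begin{lemma}\label{Fourier} Let $2\leq q<\infty$, and let $\xi$ be a random element of $\Zmn$ with $\mathbb{P}(\xi_j\neq0)\leq\beta$ for every $j$. Then each $v\in L_q(\Zmn;L_q(\Omega))$ satisfies
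$$\E_\xi\|\Delta_\xi P_lv\|^q\leq2^{q-2}\,\frac{\beta m^2}{l^2}\,\|v\|^q.$$
\end{lemma}

\begin{proof} By Fubini's theorem, it suffices to treat scalar functions. Set $\lambda=l^2/m^2$. For $1\leq k\leq m/2$ and $y=\pi k/m$, consider
$$d(k)=\frac1{2l+1}\sum_{|a|\leq l}\cos(2ay)=\frac{\sin((2l+1)y)}{(2l+1)\sin y}.$$
If $(2l+1)y\geq\pi$, then $|d(k)|\leq1/2$. Otherwise $d(k)\geq0$, and the inequality $\cos t\leq1-2t^2/\pi^2$ on $[-\pi,\pi]$ gives $d(k)\leq1-\lambda$. In both cases $|d(k)|\leq e^{-\lambda}$.

Let $\chi$ be a character of $\Zmn$ that depends on exactly $s$ coordinates. Then $P_l$ multiplies $\chi$ by a number of modulus at most $e^{-\lambda s}$, and $\E|\chi(\xi)-1|^2\leq4\beta s$. Since $4\beta se^{-2\lambda s}\leq\beta/\lambda$, Parseval's identity proves the case $q=2$. The operator sending $v$ to the function $(\ep,\xi)\mapsto\Delta_\xi P_lv(\ep)$ has norm at most $2$ between the $L_\infty$-spaces. The Riesz--Thorin theorem gives the remaining cases.
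\end{proof}

A qualitative version holds throughout the class $\U$.

\begin{lemma}\label{U lemma} Let $Y\in\U$, $2\leq q<\infty$ and $\theta>0$. There is $\sigma>0$ with the following property. If $m^2\leq\sigma n$, and $v\in L_q(\Zmn;Y)$ satisfies $\|\Delta_\del v\|\leq\sigma\|v\|$ for all $\del\in\{-1,0,1\}^n$, then
$$\frac1n\sum_{j=1}^n\|\Delta_{\frac m2\mathbf{e}_j}v\|^q\leq\theta\|v\|^q.$$
\end{lemma}

\begin{proof} Let $\phi$ be a uniform embedding of $B_Y$ in a Hilbert space $\mathcal{H}$. It is bounded, since $B_Y$ is bounded and convex. Define $\Phi\colon Y\to\mathbb{R}\oplus\mathcal{H}$ by $\Phi(0)=0$ and
$$\Phi(y)=\|y\|^{q/2}\big(1,\phi(y/\|y\|)\big).$$
For pairs with $\|y\|=1\geq\|y'\|$, the quantities $\|y-y'\|$ and $\|\Phi(y)-\Phi(y')\|$ are bounded, and one tends to zero if and only if the other does. By homogeneity, for each $t>0$ there is $C_t$ such that for all $y,y'\in Y$,
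\begin{align}
\|\Phi(y)-\Phi(y')\|^2&\leq t(\|y\|^q+\|y'\|^q)+C_t\|y-y'\|^q,\label{Phi 1}\\
\|y-y'\|^q&\leq t(\|y\|^q+\|y'\|^q)+C_t\|\Phi(y)-\Phi(y')\|^2.\label{Phi 2}
\end{align}

Assume that $\|v\|=1$, and let $h=\Phi\circ v$. Its $L_2$-norm $\|h\|_2$ is bounded in terms of $\phi$. By \eqref{Phi 1}, $\|h-P_1h\|_2^2\leq2t+C_t\sigma^q$ for every $t>0$. Let $\xi$ be uniformly distributed on the points $\frac m2\mathbf{e}_j$. Lemma \ref{Fourier} with exponent $2$ and $\beta=1/n$ gives $\E\|\Delta_\xi P_1h\|_2^2\leq\sigma\|h\|_2^2$. Since
$$\|\Delta_\xi h\|_2\leq2\|h-P_1h\|_2+\|\Delta_\xi P_1h\|_2,$$
the quantity $\E\|\Delta_\xi h\|_2^2$ tends to zero with $\sigma$, uniformly in $v$, $m$ and $n$. By \eqref{Phi 2}, so does $\E\|\Delta_\xi v\|^q$.
\end{proof}

Let $2<p<\infty$. We say that $X$ \emph{contains $\ell_p^n$'s} if for every $n$ there are $u_1,\dots,u_n\in X$ such that
$$\|a\|_p\leq\Big\|\sum_{j=1}^na_ju_j\Big\|\leq2\|a\|_p\quad\text{for all } a\in\mathbb{R}^n.$$
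By the Maurey--Pisier theorem \cite{MP}, this holds if $q_X=p$ or $q_X=\infty$. In such a space, take $2n$ vectors as above and define $\iota\colon\Zmn\to X$ by
$$\iota(\ep)=\sum_{j=1}^n\Big(\cos\frac{2\pi\ep_j}m\,u_{2j-1}+\sin\frac{2\pi\ep_j}m\,u_{2j}\Big).$$
Then $\|\iota(\ep)\|\leq2n^{1/p}$. If $\xi\in\{0,m/2\}^n$ has $|\xi|$ non-zero coordinates and $\del\in\{-l,\dots,l\}^n$, then
$$|\xi|^{1/p}\leq\|\iota(\ep+\xi)-\iota(\ep)\|\leq4|\xi|^{1/p},\qquad\|\iota(\ep+\del)-\iota(\ep)\|\leq4\pi n^{1/p}\frac lm.$$

Given an $\eta$-quasisymmetric embedding $f\colon X\to Y$, a point $x\in X$ and an exponent $q$, define $F\in L_q(\Zmn;Y)$ and $\omega$ by
\begin{equation}\label{F def}F(\ep)=f(x+\iota(\ep)),\qquad\omega(s)=\big(\E_\ep\,\rho(x+\iota(\ep),s)^q\big)^{1/q}.\end{equation}
For $\xi\neq0$ and $\del$ as above, Lemma \ref{rho lemma} gives
\begin{equation}\label{F est}\|\Delta_\xi F\|\asymp\omega(|\xi|^{1/p}),\qquad\|\Delta_\del F\|\lesssim\omega(n^{1/p}l/m),\qquad\omega(ts)\leq\eta(t)\omega(s).\end{equation}

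\section{The proofs of Theorems \ref{Ribe thm} and \ref{embedding thm}}

We first show that, on average, $f$ cannot stretch small scales too much.

\begin{lemma}\label{growth} Suppose that $X$ contains $\ell_p^n$'s for some $2<p<\infty$, that $Y\in\U$ has cotype $q$, and that $f\colon X\to Y$ is a quasisymmetric embedding. There is a constant $C$ such that for each integer $k\geq1$, some finitely supported probability measure $\mu$ on $X$ satisfies
$$\int\rho(x+z,1)^q\,d\mu(z)\leq\frac Ck\int\rho(x+z,k^{1/p})^q\,d\mu(z)\quad\text{for all }x\in X.$$
\end{lemma}

\begin{proof} Fix $1/p<\kappa<1/2$. Let $n$ be large and $m=2\lceil n^\kappa\rceil$, and let $\mu$ be the law of $\iota(\ep)$. Fix $x$, and define $F$ and $\omega$ by \eqref{F def}. Let $\xi^1,\dots,\xi^k$ be independent and uniformly distributed on the points $\frac m2\mathbf{e}_j$, and set $v_i=\Delta_{\xi^i}F$. By \eqref{F est}, we have $\|v_i\|\asymp\omega(1)$, and for $\del\in\{-1,0,1\}^n$,
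$$\|\Delta_\del v_i\|\leq2\|\Delta_\del F\|\lesssim\eta(n^{1/p}/m)\|v_i\|.$$
Both $n^{1/p}/m$ and $m^2/n$ tend to zero as $n\to\infty$. By Lemma \ref{U lemma}, we may therefore choose $n$, independently of $x$, so that $\E\|\Delta_{\xi^{i'}}v_i\|\leq k^{-2}\omega(1)$ whenever $i\neq i'$. Fix an outcome for which
$$\sum_{i\neq i'}\|\Delta_{\xi^{i'}}v_i\|\leq\omega(1).$$

For $I\subseteq\{1,\dots,k\}$, write $\xi^I=\sum_{i\in I}\xi^i$. Telescoping gives
$$\Delta_{\xi^I}F=\sum_{i\in I}\tau_{\xi^{I\cap[1,i)}}v_i,$$
and $\|\tau_{\xi^{I'}}v_i-v_i\|\leq\sum_{i'\in I'}\|\Delta_{\xi^{i'}}v_i\|$ for any set $I'$. Since $|\xi^I|\leq k$,
$$\Big\|\sum_{i\in I}v_i\Big\|\leq\|\Delta_{\xi^I}F\|+\omega(1)\lesssim\omega(k^{1/p}).$$
Hence $\|\sum_i\pm v_i\|\lesssim\omega(k^{1/p})$ for every choice of signs. The space $L_q(\Zmn;Y)$ has cotype $q$ with the same constant as $Y$, so $k\,\omega(1)^q\leq C\omega(k^{1/p})^q$.
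\end{proof}

When $q_X=q_Y$, this yields a location at which $f$ is bi-Lipschitz over a long range of scales. Choosing a scale by pigeonholing and then using uniform convexity is a standard device; compare \cite{BJLPS}.

\begin{proposition}\label{flat} Let $f\colon X\to Y$ be an $\eta$-quasisymmetric embedding, where $Y\in\U$. Then $q_X\leq q_Y$. If $q_X=q_Y>2$, then for each finite-dimensional subspace $E\neq\{0\}$ of $X$ and each integer $N\geq2$, there are $x_0\in X$ and $s,\Lambda>0$ such that
\begin{equation}\label{flat eq}\rho(x,t)\asymp\Lambda t\quad\text{for all }x\in x_0+NsB_E\text{ and }s\leq t\leq Ns.\end{equation}
The implied constants depend only on $\eta$.
\end{proposition}

\begin{proof} We may assume that $q_X>2$. Suppose that $X$ contains $\ell_p^n$'s, $2<p<\infty$, and let $q>q_Y$. Fix $E$, $N$, a unit vector $e\in E$, an integer $J\geq1$, and $0<\theta<1$. Let $\mu$ be the measure given by Lemma \ref{growth} for $k=\lceil N^{Jp}\rceil$. Let $\nu$ be the convolution of $\mu$ with the probability measure on $E$ whose density is proportional to $e^{-\lambda\|w\|}$, where $\exp(\lambda N^J)=1+\theta$. For every Borel function $\Psi\geq0$,
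\begin{equation}\label{quasi-invariant}\int\Psi(x+u)\,d\nu(x)\leq(1+\theta)\int\Psi\,d\nu\quad\text{whenever }u\in N^JB_E.\end{equation}
Define
$$\psi_s(x)=\frac{\|f(x+se)-f(x)\|}s,\qquad A(s)=\|\psi_s\|_{L_q(\nu)}.$$
By Lemma \ref{rho lemma}, $\psi_s(x)\asymp\rho(x,s)/s$, and this grows at most polynomially in $x$. Thus $0<A(s)<\infty$. Integrating Lemma \ref{growth} over $x\in E$ gives
\begin{equation}\label{A est}A(1)\leq C N^{J(1-p/q)}A(N^J),\end{equation}
where $C$ does not depend on $E$, $N$, $J$ or $\theta$. On the other hand, the triangle inequality and \eqref{quasi-invariant} give $A(N^J)\leq2A(1)$. Letting $J\to\infty$ shows that $p\leq q$. Since $q>q_Y$ was arbitrary, the Maurey--Pisier theorem yields $q_X\leq q_Y$.

Now suppose that $p=q_X=q_Y$. The number $\theta$ will be chosen small in terms of $N$, $\dim E$, $p$ and $\eta$. Given $\theta$, choose $q\in(p,p+1]$ with $N^{1-p/q}\leq1+\theta$, and then choose $J$ with $C\leq(1+\theta)^J$. By \eqref{A est}, there is $s\in\{1,N,\dots,N^{J-1}\}$ such that
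$$A(s)\leq(1+\theta)^2A(Ns).$$
Set $\psi=\psi_{Ns}$ and $\phi_i(x)=\psi_s(x+ise)$ for $0\leq i<N$, and let $\bar\phi$ be the mean of the functions $\phi_i$. With norms taken in $L_q(\nu)$,
$$0\leq\psi\leq\bar\phi\quad\text{and}\quad\|\phi_i\|\leq(1+\theta)^3\|\psi\|.$$
The spaces $L_q(\nu)$, $p\leq q\leq p+1$, have a common modulus of uniform convexity. Hence $\|\phi_i-\bar\phi\|/\|\psi\|$ tends to zero with $\theta$. So does $\|\bar\phi-\psi\|/\|\psi\|$, because $\|\bar\phi-\psi\|^q\leq\|\bar\phi\|^q-\|\psi\|^q$. Thus the set
$$\mathcal{B}=\Big\{x:\phi_i(x)>\Big(1+\frac1{2N}\Big)\psi(x)\text{ for some }i\Big\}$$
satisfies
$$\int_{\mathcal{B}}\psi^q\,d\nu\leq(2N)^q\sum_i\|\phi_i-\psi\|^q\leq\theta'\|\psi\|^q,$$
where $\theta'$ depends only on $\theta$, $N$ and $p$, and tends to zero with $\theta$.

Let $\mathcal{N}$ be an $s$-net of $NsB_E$; it has at most $(3N)^{\dim E}$ points. By Lemma \ref{rho lemma}, $\psi(x+u)\asymp\psi(x)$ for $u\in\mathcal{N}$. Together with \eqref{quasi-invariant}, this gives
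$$\sum_{u\in\mathcal{N}}\int_{\mathcal{B}-u}\psi^q\,d\nu\leq C(\eta,p)(3N)^{\dim E}\theta'\|\psi\|^q<\|\psi\|^q$$
when $\theta$ is small. So there is $x_0$ for which $x_0+\mathcal{N}$ does not meet $\mathcal{B}$.

If $x\notin\mathcal{B}$ and $1\leq i\leq N$, then the triangle inequality gives
$$\|f(x+ise)-f(x)\|\leq s\sum_{j<i}\phi_j(x)\leq2is\,\psi(x)$$
and
$$\|f(x+ise)-f(x)\|\geq Ns\,\psi(x)-s\sum_{j\geq i}\phi_j(x)\geq\Big(i-\frac12\Big)s\,\psi(x).$$
By Lemma \ref{rho lemma}, \eqref{flat eq} now holds with $\Lambda=\psi(x_0)$ for all $x\in x_0+\mathcal{N}$. Every point of $x_0+NsB_E$ is within distance $s$ of such a point, so Lemma \ref{rho lemma}(iii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding thm}] Proposition \ref{flat} gives the first assertion. For the second, let $E\subseteq X$ be finite-dimensional, and apply Proposition \ref{flat} with $N\geq1/\del_E$. By \eqref{flat eq} and Lemma \ref{rho lemma},
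$$\|f(x)-f(x')\|\asymp\Lambda\|x-x'\|$$
for all $x,x'\in x_0+NsB_E$ with $\|x-x'\|\geq s$. Thus a $(1/N)$-net of $B_E$ embeds in $Y$ with distortion depending only on $\eta$, and Theorem \ref{discretization} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Ribe thm}] Let $f\colon X\to Y$ be an $\eta$-quasisymmetric homeomorphism. Then $X$ is infinite-dimensional, and $q_X\leq q_Y<\infty$ by Theorem \ref{embedding thm}. By Lemma \ref{rho lemma}, $B_X$ embeds uniformly in a ball of $Y$, and hence in a Hilbert space. So $X\in\U$. Theorem \ref{embedding thm} applied to $f^{-1}$ gives $q_Y\leq q_X$, and its second assertion now applies to both $f$ and $f^{-1}$.
\end{proof}

\begin{example} Let $2<p<\infty$. The spaces $\ell_p\oplus\ell_r$, $1\leq r\leq2$, have the same cotypes but different types. Hence no two of them are quasisymmetrically equivalent. Moreover, $\ell_p\oplus\ell_1$ does not embed quasisymmetrically in $L_p$, although each of its summands does.
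\end{example}

\section{Mappings into $L_p$}

Proposition \ref{flat} finds a good location somewhere in $X$. To construct projections we need control inside a prescribed ball. For maps into $L_p$, Clarkson's inequality lets us double the number of moving coordinates repeatedly, with errors that are summable. In this section the implied constants may also depend on $p$.

\begin{proposition}\label{smoothing} Let $2<p<\infty$. Suppose that $X$ contains $\ell_p^n$'s, and let $f\colon X\to L_p(\Omega)$ be an $\eta$-quasisymmetric embedding. For all $0<r\leq R$, there is a finitely supported probability measure $\mu$ on $RB_X$ such that
$$\Big(\int\rho(x+z,r)^p\,d\mu(z)\Big)^{1/p}\lesssim\frac rR\,\rho(x,R)\quad\text{for all }x\in X.$$
\end{proposition}

\begin{proof} By scaling we may assume that $r=1$. We may also assume that $R$ is larger than any given constant depending on $\eta$ and $p$, since otherwise the point mass at $0$ will do. Let $n=\lfloor(R/2)^p\rfloor$ and $m=8n$, and let $\mu$ be the law of $\iota(\ep)$. Fix $x$, and define $F$ and $\omega$ by \eqref{F def} with $q=p$. We must show that $\omega(1)\lesssim n^{-1/p}\rho(x,R)$.

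For $1/n\leq\beta\leq1/2$, let $\xi$ and $\xi'$ be independent random elements of $\{0,m/2\}^n$ whose coordinates are independent and non-zero with probability $\beta$. Set
$$a(\beta)=\big(\E\|\Delta_\xi F\|^p\big)^{1/p}.$$
The Paley--Zygmund inequality shows that $|\xi|>\beta n/2$ with probability at least $1/8$. Hence, by \eqref{F est} and the bound $\|\iota(\ep)\|\leq R$,
\begin{equation}\label{a bounds}\omega\big((\beta n)^{1/p}\big)\lesssim a(\beta)\leq2\rho(x,R).\end{equation}

We first estimate the second differences of $F$. Let $\kappa=\frac12(\frac1p+\frac12)$ and $l=\lfloor m\beta^\kappa/4\rfloor$. Since $m\beta^\kappa/4\geq2$, we have $l\geq1$ and $\beta^\kappa/8\leq l/m\leq\beta^\kappa/4$. For $v=\Delta_\xi F$, estimates \eqref{F est} and \eqref{a bounds} give
$$\|v-P_lv\|\leq2\max_{\del\in\{-l,\dots,l\}^n}\|\Delta_\del F\|\lesssim\omega(n^{1/p}\beta^\kappa)\lesssim\beta^{\alpha(\kappa-1/p)}a(\beta).$$
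Lemma \ref{Fourier} gives $\E_{\xi'}\|\Delta_{\xi'}P_lv\|^p\lesssim\beta^{1-2\kappa}\|v\|^p$. As $\|\Delta_{\xi'}v\|\leq2\|v-P_lv\|+\|\Delta_{\xi'}P_lv\|$, there are $C_1,\gamma>0$, depending only on $\eta$ and $p$, such that
\begin{equation}\label{second diff}\big(\E\|\Delta_{\xi'}\Delta_\xi F\|^p\big)^{1/p}\leq C_1\beta^\gamma a(\beta).\end{equation}

Now let $v'=\Delta_{\xi'}F$. Since $2\xi'=0$ in $\Zmn$,
$$v-v'=\tau_{\xi'}\Delta_{\xi+\xi'}F\quad\text{and}\quad v+v'=\Delta_{\xi+\xi'}F-\Delta_{\xi'}\Delta_\xi F.$$
Clarkson's inequality $2(\|v\|^p+\|v'\|^p)\leq\|v+v'\|^p+\|v-v'\|^p$ therefore yields
$$\big(\|v\|^p+\|v'\|^p\big)^{1/p}\leq\|\Delta_{\xi+\xi'}F\|+\|\Delta_{\xi'}\Delta_\xi F\|.$$
The coordinates of $\xi+\xi'$ are independent and non-zero with probability $2\beta(1-\beta)$. Taking $p$th moments and using \eqref{second diff}, we obtain
\begin{equation}\label{doubling}2^{1/p}(1-C_1\beta^\gamma)\,a(\beta)\leq a\big(2\beta(1-\beta)\big).\end{equation}

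Choose $0<\beta_*\leq1/4$ with $C_1\beta_*^\gamma\leq1/2$; we may assume that $1/n\leq\beta_*$. Set $\beta_0=1/n$ and $\beta_{i+1}=2\beta_i(1-\beta_i)$, and let $K$ be the first index with $\beta_K>\beta_*$. For $i<K$ we have $\frac32\beta_i\leq\beta_{i+1}\leq2\beta_i$. It follows that
$$2^K\geq\beta_*n\quad\text{and}\quad\prod_{i<K}(1-C_1\beta_i^\gamma)\gtrsim1.$$
Iterating \eqref{doubling} and applying \eqref{a bounds} at both ends gives
$$\omega(1)\lesssim a(1/n)\lesssim n^{-1/p}a(\beta_K)\lesssim n^{-1/p}\rho(x,R).\qedhere$$
\end{proof}

To distinguish $\ell_p$ from $L_p$ we use two known results. For an infinite set $\mathbb{M}\subseteq\mathbb{N}$, let $[\mathbb{M}]^k$ denote the collection of its $k$-element subsets. The first result is a special case of \cite[Theorem 4.2]{KR}, and the second is from \cite{JO}.

\begin{theorem}[Kalton--Randrianarivony]\label{KR thm} Let $1<p<\infty$. Suppose that $\Phi\colon[\mathbb{N}]^k\to\ell_p$ satisfies $\|\Phi(I)-\Phi(I')\|\leq L$ whenever $|I\setminus I'|=1$. Then $\Phi([\mathbb{M}]^k)$ has diameter at most $3Lk^{1/p}$ for some infinite $\mathbb{M}\subseteq\mathbb{N}$.
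\end{theorem}

\begin{theorem}[Johnson--Odell]\label{JO thm} Let $2<p<\infty$, and let $X$ be an infinite-dimensional closed subspace of $L_p$ that contains no isomorphic copy of $\ell_2$. Then $X$ is isomorphic to a subspace of $\ell_p$. If $X$ is also complemented in $L_p$, then it is isomorphic to $\ell_p$.
\end{theorem}

\begin{lemma}\label{no l2} Let $2<p<\infty$. If $q_X=p$ and there is a quasisymmetric embedding $f\colon X\to\ell_p$, then $X$ contains no isomorphic copy of $\ell_2$.
\end{lemma}

\begin{proof} Suppose that $c\|a\|_2\leq\|\sum_ia_iu_i\|\leq\|a\|_2$ for some vectors $u_i\in X$, some $c>0$, and all $a\in\ell_2$. For $k\geq2$ and $I\in[\mathbb{N}]^k$, set $x_I=k^{-1/2}\sum_{i\in I}u_i\in B_X$. Let $\mu$ be given by Proposition \ref{smoothing} with $r=\sqrt{2/k}$ and $R=1$, and define
$$\Phi(I)=f(x_I+\cdot)\in L_p(\mu;\ell_p).$$
As $\mu$ is finitely supported, this space is isometric to $\ell_p$.

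If $|I\setminus I'|=1$, then $\|x_I-x_{I'}\|\leq r$, and so
$$\|\Phi(I)-\Phi(I')\|\lesssim r\rho(x_I,1)\lesssim k^{-1/2}\rho(0,1).$$
If $I$ and $I'$ are disjoint, then for each $z\in B_X$ the points $x_I+z$ and $x_{I'}+z$ lie in $2B_X$ and are at distance at least $c$. By Lemma \ref{rho lemma}, $\|\Phi(I)-\Phi(I')\|\geq c'$ for some $c'>0$ independent of $k$. Theorem \ref{KR thm} now gives $c'\lesssim k^{1/p-1/2}\rho(0,1)$, which is false for large $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{subspace cor}] A linear isomorphic embedding is quasisymmetric. Conversely, suppose that $X$ embeds quasisymmetrically in $Y$. Then $X$ is separable, and by Theorem \ref{embedding thm}, $q_X=p$ and $X$ is $D$-finitely representable in $L_p$ for some $D$. A separable space with the latter property is isomorphic to a subspace of $L_p$ \cite[Section 7]{LP}. If $Y=\ell_p$, apply Lemma \ref{no l2} and Theorem \ref{JO thm}.
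\end{proof}

\section{The proof of Theorem \ref{lp thm}}

We construct a projection by averaging the chain rule, in the spirit of \cite{Ribe2} and \cite{HM}. The maps must first be made smooth. The next lemma is a form of an observation of Begun \cite{Begun}.

\begin{lemma}\label{mollify} Let $E$ be a finite-dimensional normed space, and let $w$ be a smooth probability density supported in $\theta B_E$, $\theta>0$. There is $r_0\in(0,\theta]$ with the following property. Let $0<r\leq r_0$ and $x\in E$, and let $h$ be a continuous map from $E$ to a Banach space such that
$$\|h(u)-h(u')\|\leq Lr\quad\text{whenever }u,u'\in x+2\theta B_E\text{ and }\|u-u'\|\leq r.$$
Then $\|D(h*w)(x)\|\leq2L$.
\end{lemma}

\begin{proof} For a unit vector $e\in E$, let $\zeta=\partial_ew-(w(\cdot+re)-w)/r$. This function is supported in $2\theta B_E$, has integral zero, and satisfies $\|\zeta\|_{L_1}\leq C_wr$, where $C_w$ depends only on $w$ and $E$. Thus
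\begin{align*}\partial_e(h*w)(x)=\int&\frac{h(x-u+re)-h(x-u)}r\,w(u)\,du\\&+\int\big(h(x-u)-h(x)\big)\zeta(u)\,du.\end{align*}
The first term has norm at most $L$. Subdividing a segment gives $\|h(x-u)-h(x)\|\leq3L\theta$ for $u\in2\theta B_E$. So the second term has norm at most $3L\theta C_wr$, which is at most $L$ for small $r$.
\end{proof}

\begin{proposition}\label{factor} Let $2<p<\infty$, and let $X$ and $Y$ be closed subspaces of $L_p$ with $q_X=q_Y=p$. Suppose that $Y$ is the range of a bounded projection $\Pi$ on $L_p$, and that there is an $\eta$-quasisymmetric homeomorphism $f\colon X\to Y$. Then there is a constant $C$ such that for each finite-dimensional $E\subseteq X$ and each $\theta_0>0$, there are linear operators $T\colon E\to L_p$ and $S\colon L_p\to X$ of norm at most $C$ with
$$\|STe-e\|\leq\theta_0\|e\|\quad\text{for all }e\in E.$$
\end{proposition}

\begin{proof} In this proof the implied constants depend only on $\eta$, $p$ and $\|\Pi\|$. Fix a smooth probability density $w$ supported in $B_E$, and let $0<\theta\leq1/2$. Let $w_1$ be a smooth probability density supported in $\theta B_E$. Choose $N$ so large that Lemma \ref{mollify} applies to $w_1$ with $r=2/N$. By Proposition \ref{flat}, after composing $f$ with a translation and dilations, we may assume that
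\begin{equation}\label{normalized}\rho_f(x,t)\asymp t\quad\text{for }x\in2B_E\text{ and }2/N\leq t\leq2.\end{equation}
Write $g=f^{-1}$.

Let $f_1=(f|_E)*w_1$. By \eqref{normalized} and Lemma \ref{mollify}, for $x\in B_E$,
\begin{equation}\label{f1}\|Df_1(x)\|\lesssim1\quad\text{and}\quad\|f_1(x)-f(x)\|\lesssim\theta.\end{equation}
Composing $\Pi$ with a sufficiently fine dyadic conditional expectation gives a finite-rank operator $Q\colon L_p\to Y$ such that $\|Q\|\leq\|\Pi\|$ and $\|Qy-y\|\leq\theta$ on the compact set $f_1(B_E)$. Let $V$ be its range, and set $f_2=Qf_1$.

We claim that
\begin{equation}\label{g close}\|g(y)-x\|\lesssim\theta\quad\text{whenever }x\in B_E\text{ and }y\in f_2(x)+3\theta B_Y.\end{equation}
Indeed, $\|y-f(x)\|\lesssim\theta$ for such points. If $t=\|g(y)-x\|>0$, then \eqref{normalized} and Lemma \ref{rho lemma} give
$$\theta\lesssim\rho_f(x,\theta)\leq\eta(\theta/t)\rho_f(x,t)\lesssim\eta(\theta/t)\,\theta.$$
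Hence $t\lesssim\theta$, as claimed. In particular, $\rho_g(y,\theta)\lesssim\theta$ for $y\in f_2(x)+2\theta B_Y$.

Let $w_2$ be a smooth probability density on $V$ supported in $\theta B_V$, and let $r'$ be the corresponding number $r_0$ from Lemma \ref{mollify}. Apply Proposition \ref{smoothing} to $g\colon Y\to X\subseteq L_p$ with the radii $r'\leq\theta$. This gives a measure $\mu$ on $\theta B_Y$. Define maps with values in $X$ by
$$g_1(y)=\int g(y+z)\,d\mu(z)\quad\text{and}\quad g_2=(g_1|_V)*w_2.$$
If $x\in B_E$, $y\in f_2(x)+2\theta B_Y$ and $\|y'-y\|\leq r'$, then
$$\|g_1(y')-g_1(y)\|\leq\int\rho_g(y+z,r')\,d\mu(z)\lesssim\frac{r'}\theta\rho_g(y,\theta)\lesssim r'.$$
Also, $g_2(f_2(x))$ is an average of values of $g$ on $f_2(x)+2\theta B_Y$. So Lemma \ref{mollify} and \eqref{g close} show that for $x\in B_E$,
\begin{equation}\label{g2}\|Dg_2(f_2(x))\|\lesssim1\quad\text{and}\quad\|g_2(f_2(x))-x\|\lesssim\theta.\end{equation}

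The space $Z=L_p(w\,dx;L_p)$ is isometric to $L_p$. Define $T\colon E\to Z$ and $S\colon Z\to X$ by
$$(Te)(x)=Df_1(x)e,\qquad S\phi=\int Dg_2(f_2(x))\,Q\phi(x)\,w(x)\,dx.$$
By \eqref{f1} and \eqref{g2}, $\|T\|\lesssim1$ and $\|S\|\lesssim1$. The chain rule and an integration by parts give
$$STe-e=\int\big(\partial_e(g_2\circ f_2)(x)-e\big)w(x)\,dx=-\int\big(g_2(f_2(x))-x\big)\partial_ew(x)\,dx.$$
Thus $\|STe-e\|\lesssim\theta\|\partial_ew\|_{L_1}$ by \eqref{g2}. As $w$ does not depend on $\theta$, it remains to take $\theta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lp thm}] Let $X$ be quasisymmetrically equivalent to a separable infinite-dimensional $\Lp$-space $Y$. Then $Y\in\U$ and $q_Y=p$, so $q_X=p$ by Theorem \ref{Ribe thm}. Since $Y$ embeds linearly in $L_p$, so does $X$, by Corollary \ref{subspace cor}. Passing to equivalent norms preserves quasisymmetry, so we may assume that we are in the setting of Proposition \ref{factor}.

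Let $E_1\subseteq E_2\subseteq\cdots$ be finite-dimensional subspaces with dense union in $X$. Let $T_j$ and $S_j$ be the operators given by Proposition \ref{factor} for $E_j$ and $\theta_0=1/j$. Let $Z$ be the ultrapower of $L_p$ along a free ultrafilter on $\mathbb{N}$; it is again an $L_p$-space. The formula $Tx=(T_jx)_j$ on $\bigcup_jE_j$ extends to a bounded operator $T\colon X\to Z$. As $X$ is reflexive, we may define a bounded operator $S\colon Z\to X$ by letting $S((\phi_j)_j)$ be the weak limit of $S_j\phi_j$ along the ultrafilter. Then $ST$ is the identity on $X$.

The separable space $T(X)$ lies in a separable closed sublattice of $Z$, and such a sublattice is isometric to a complemented subspace of $L_p$. Hence $X$ is isomorphic to a complemented subspace of $L_p$. It is not isomorphic to a Hilbert space, since $q_X>2$, and so it is an $\Lp$-space.

Finally, suppose that $Y=\ell_p$. By Lemma \ref{no l2}, $X$ contains no isomorphic copy of $\ell_2$. As in the uniform case \cite{JLS}, Theorem \ref{JO thm} now shows that $X$ is isomorphic to $\ell_p$.
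\end{proof}

\end{document}
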